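# Order Is Enough: Submodular Minimization from Comparisons in Quasi-Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the minimization of a submodular function $f$ on $n$ elements when the algorithm never sees a value of $f$ and may only ask which of two sets has the smaller value. Efficient algorithms in this model have relied on special structure, such as symmetry. We give a randomized algorithm that finds an exact minimizer of *any* real-valued submodular function in time $n^{\mathrm{polylog}(n)}$. The bound counts all computation as well as the comparisons, and it does not depend on the magnitude or spacing of the values. Our main tool is a separation routine that combines Gaussian integration by parts with no-regret learning. It produces cutting planes even though the subgradients of the Lovász extension cannot be computed.

## 1 Introduction

Submodular function minimization is a basic problem of combinatorial optimization, with minimum $s$–$t$ cut as its best-known special case. Given an oracle for the values of the function, it is solvable in strongly polynomial time [GLS88, Sch00, IFF01].

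Values, however, are not always available. Consider a firm that must split its activities between two sites, and pays for each pair of related activities that it separates. A manager may be able to tell which of two plans is cheaper without being able to price either. Such settings are captured by a *comparison oracle*, which receives sets $S,T$ and reports the sign of $f(S)-f(T)$ [BVW16, CA+25, FW26].

Comparisons determine the minimizers, but they do not support the classical algorithms. Those algorithms add up marginal values measured at different sets, and comparisons do not reveal even the sign of such a sum. Fox and Woodruff [FW26] recently showed how to minimize *symmetric* submodular functions from comparisons. In this work we ask whether general submodular functions can be minimized without exponential computation.

### 1.1 Our Results

**Theorem 1 (Minimization from Comparisons; Theorem 3.1).** *There is a randomized algorithm that, given a comparison oracle for a real-valued submodular function on $n$ elements, runs in time $n^{\mathrm{polylog}(n)}$ and returns an exact minimizer with probability $1-2^{-\Omega(n)}$.*

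To our knowledge, this is the first algorithm for the general problem with subexponential running time. Equivalently, it minimizes any unknown strictly increasing transformation of a submodular function from its values. We do not obtain polynomial time, which remains open, and we have not optimized the exponent.

### 1.2 Our Techniques

**Small improvements suffice.** We keep the best known set for every short list of membership constraints. For some list, the minimizer lies in a lattice generated by known sets whose values barely exceed the current best. It is enough to improve slightly on such generators.

**A ladder of values.** Unless we improve on the generators directly, submodularity yields a sequence of sets whose values grow by factors of $1+1/\mathrm{polylog}(n)$. The sequence is short, so we can guess it together with its values. Comparisons with these sets then estimate $f$ to within a small relative error.

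**Separation from coarse estimates.** These estimates are too coarse to give subgradients, since their errors accumulate over $n$ marginals. We therefore write $f$ as an integral of threshold indicators, and let every threshold keep its own prediction of the minimizer. We perturb the query point by a Gaussian combination of these predictions. Integration by parts turns the large error in the gradient into a small error in the value. The argument fails only if the perturbation greatly increases the value. In that case we recurse on the perturbed point, and the recursion has depth $O(\log n)$.

### 1.3 Related Work

**Comparison oracles.** Balcan, Vitercik and White [BVW16] studied learning set functions from comparisons. Cohen-Addad et al. [CA+25] showed that polynomially many comparisons suffice to optimize a linear objective over any set system, although their general method is not computationally efficient. They also gave efficient algorithms for several specific problems. The closest work to ours is [FW26], which treats symmetric functions and, in particular, global minimum cuts.

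**Submodular minimization.** We use the greedy vectors and convex extension of [Edm70, Lov83], and the standard extension of a function from a lattice to all sets [Sch00]. Our termination argument charges scales to ordered pairs of elements, in the spirit of [IFF01]. Enumeration of short lists of membership constraints also appears in [NSZ19].

**Other tools.** We use Gaussian integration by parts [Ste81] and two standard regret bounds [FS97, Zin03]. Placing noise on a binary tree of thresholds is familiar from private counting [DNPR10].

## 2 Model and Preliminaries

**The setting.** Add two dummy elements $s,t$ to the ground set. Call the result $V$, and let $n=|V|$. A *cut* is a set that contains $s$ and omits $t$, and we view $f$ as a function on cuts. A cut *separates* the pair $(a,b)$ if it contains $a$ and omits $b$. Submodularity means
$$f(S\cup T)+f(S\cap T)\le f(S)+f(T).$$

For the analysis, fix a minimizing cut $H$ and shift $f$ so that $f(H)=0$. Thus $f\ge0$. We assume that $n$ exceeds a sufficiently large constant. Each comparison costs unit time, as does each elementary operation on the algorithm's own real numbers and each Gaussian or exponential sample.

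**Observation 2.1.** *Let $S$ be a cut, and let $G_{ab}$ separate $(a,b)$ for all $a\in S$, $b\notin S$. Then $S=\bigcap_{b\notin S}\bigcup_{a\in S}G_{ab}$, and $f(S)\le n^2\max f(G_{ab})$.*

Indeed, each union contains $S$ and omits $b$. Since $f\ge 0$, the value of a union or intersection of cuts is at most the sum of their values.

**Parameters.** Logarithms are to base 2. Set
$$\ell=\lceil200\log n\rceil,\quad \varepsilon=\ell^{-10},\quad \eta=\varepsilon/3,\quad k=\ell^{11},\quad \Delta=\eta/k,\quad q=\ell^{22}.$$
Since $k\eta=q\Delta=\ell/3$,
$$(1+\eta/2)^{k-1}>n^3\qquad\text{and}\qquad(1+\Delta/2)^{q-1}>n^3.\tag{1}$$

**The Lovász extension.** Given $y\in\mathbb R^V$, list the elements as $\pi_1,\dots,\pi_n$ in decreasing order of $y$, breaking ties by a fixed order. The prefixes $X_j=\{\pi_1,\dots,\pi_j\}$ form the *chain* of $y$. For $\varphi:2^V\to\mathbb R$ with $\varphi(\emptyset)=\varphi(V)=0$, let
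$$\nabla\varphi(y)=\sum_{j<n}\varphi(X_j)(\mathbf e_{\pi_j}-\mathbf e_{\pi_{j+1}}),\qquad \hat\varphi(y)=\sum_{j<n}\varphi(X_j)(y_{\pi_j}-y_{\pi_{j+1}}).$$
Both are linear in $\varphi$, and $\hat\varphi$ is Lipschitz and positively homogeneous. If $0\le\varphi\le L$, then $\|\nabla\varphi(y)\|_\infty\le L$ and $0\le\hat\varphi(y)\le L(\max_a y_a-\min_a y_a)$.

If $\varphi$ is submodular, then $\hat\varphi$ is convex, and [Edm70, Lov83]
$$\langle\nabla\varphi(y),\mathbf 1_X\rangle\le\varphi(X)\quad\text{for all }y\text{ and }X.\tag{2}$$

**Observation 2.2.** *Let $y(\xi)=\sum_j\xi_jv_j$ for fixed vectors $v_j$. For almost every $\xi$, we have $\frac{\partial}{\partial\xi_j}\hat\varphi(y(\xi))=\langle\nabla\varphi(y(\xi)),v_j\rangle$.*

Indeed, two coordinates of $y(\xi)$ agree either identically or only on a hyperplane. Away from these hyperplanes the chain is locally constant.

**Regret bounds.** The following hold for arbitrary adaptive sequences of $T$ losses.

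- With $K$ options and losses in $[-L,L]$, the distributions chosen by Hedge have total loss within $2L\sqrt{T\ln K}$ of the best fixed distribution [FS97].
- On a compact convex set of diameter at most $\sqrt n$, with linear losses of Euclidean norm at most $L$, projected online gradient descent has regret at most $L\sqrt{nT}$ [Zin03].

## 3 Exact Minimization from Small Improvements

In this section we prove our main theorem, assuming an improvement step that is constructed in Sections 4 and 5.

**Theorem 3.1 (Minimization from Comparisons).** *A minimizer of $f$ can be found from comparisons in time $n^{O(\log^{22}n)}$, with probability $1-2^{-\Omega(n)}$.*

Let $\mathcal G$ be a nonempty family of cuts. Write $a\to b$ if no member of $\mathcal G$ separates $(a,b)$. This is a preorder. Let
$$\operatorname{cl}X=\{b: a\to b\text{ for some }a\in X\},$$
and let $\mathcal L(\mathcal G)$ be the family of cuts $S$ with $\operatorname{cl}S=S$. By Observation 2.1, these are exactly the cuts obtainable from $\mathcal G$ by unions and intersections. The only other closed sets are $\emptyset$ and $V$.

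**Proposition 3.2 (Improvement).** *There is a procedure* Improve *that, given a family $\mathcal G$ of at most $n^2$ cuts, returns a cut $S\in\mathcal L(\mathcal G)$ in time $n^{O(k^2)}$. If $H\in\mathcal L(\mathcal G)$, then with probability at least $1-k2^{-n}$,*
$$f(S)\le\frac{1}{1+\Delta}\max_{G\in\mathcal G}f(G).$$

A *pattern* is a nonempty set of at most $q$ ordered pairs that are all separated by a single cut. There are at most $n^{2q}$ patterns. For each pattern $P$ we store such a cut $B(P)$. Initially it consists of $s$ and the first entries of the pairs in $P$. A *sweep* has two steps.

1. For each $P$, let $A$ and $Z$ be the sets of its first and second entries. Replace $B(P)$ by $\bigcap_{b\in Z}\bigcup_{a\in A}B(\{(a,b)\})$ if this lowers its value.
2. For each $P$ with $|P|<q$, and each pair $e^*$ for which $P+e^*$ is a pattern, run Improve on
$$\mathcal G=\{B(P+e): P+e\text{ is a pattern and } f(B(P+e))\le f(B(P+e^*))\}.$$
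After all runs, replace each $B(P)$ by the best cut returned for $P$, if this lowers its value.

Unions and intersections preserve separation, so $B(P)$ always separates the pairs of $P$.

Call a pair *true* if $H$ separates it, and a pattern *true* if all its pairs are. Let $M$ be the maximum of $f(B(\{e\}))$ over true pairs $e$. This quantity never increases, and Step 1 does not change it.

**Lemma 3.3.** *After Step 1, every true pattern $P$ has $f(B(P))\le n^2M$. If $M>0$, then with probability at least $1-k2^{-n}$, Step 2 lowers $f(B(P))$ by at least $\Delta M/4$ for some true $P$.*

*Proof.* If $P$ is true, then every pair in $A\times Z$ is true. This gives the first claim.

Start from a true one-pair pattern of value $M$. As long as possible, add a true pair that increases the stored value by a factor greater than $1+\Delta/2$. By (1) and the first claim, this stops at a pattern $P$ with $|P|<q$ and $f(B(P))\ge M$.

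Let $e^*$ maximize $f(B(P+e))$ over true pairs $e$. The corresponding family $\mathcal G$ contains a separator of every true pair, so $H\in\mathcal L(\mathcal G)$. Its values are at most $(1+\Delta/2)f(B(P))$. By Proposition 3.2, with the stated probability the returned cut has value at most
$$\frac{1+\Delta/2}{1+\Delta}f(B(P))\le(1-\Delta/4)f(B(P)).\qquad\blacksquare$$

We are now ready to prove Theorem 3.1.

*Proof of Theorem 3.1.* Perform $n^2$ epochs of $n^{2q+6}$ sweeps each, and return $B(\{(s,t)\})$. The running time is $n^{O(q+k^2)}$. With probability $1-2^{-\Omega(n)}$, the conclusion of Lemma 3.3 holds in every sweep. Assume that it does.

Consider an epoch that starts with $M=M_0>0$. After its first step, the stored values of the true patterns sum to at most $n^{2q+2}M_0$. While $M\ge M_0/n^3$, each sweep lowers this sum by more than $M_0/n^4$. Hence the epoch ends with $M<M_0/n^3$.

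Let $\kappa(a,b)$ be the minimum value of a cut separating $(a,b)$. We claim that at any time, some $\kappa(a,b)$ lies in $[M/n^2,M]$. Take a stored cut $S$ of value $M$. Every pair separated by $S$ has $\kappa\le M$, and by Observation 2.1 one of them has $\kappa\ge M/n^2$.

If $M$ were positive at the end, the $n^2+1$ epoch boundaries would give $n^2+1$ disjoint intervals, each containing some $\kappa(a,b)$. There are at most $n^2$ pairs, so $M=0$ at the end. Since $(s,t)$ is true, the output is a minimizer. $\blacksquare$

## 4 Improvement via Ladders

In this section we prove Proposition 3.2. Write $\mathcal L=\mathcal L(\mathcal G)$, and assume $H\in\mathcal L$.

Improve returns the best cut that it generates, counting the members of $\mathcal G$. We may therefore assume $\max_{\mathcal G}f>0$, and rescale $f$ in the analysis so that $\max_{\mathcal G}f=1+\Delta$. Then $0\le f\le 2n^2$ on $\mathcal L$, and it suffices to generate a cut of value below 1.

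**Definition 4.1 (Ladder).** A *ladder* consists of cuts $R_1,\dots,R_{J-1}\in\mathcal L$ and weights $w_1,\dots,w_J$, where $1\le J\le k$. Given $r\le n^3$, put $r_0=1$, $r_i=f(R_i)$ for $0<i<J$, and $r_J=r$. The ladder is *accurate up to $r$* if, for every $i$:

- $r_{i-1}<r_i\le(1+\varepsilon)r_{i-1}$, and
- $w_i$ equals $r_i-r_{i-1}$ rounded down to a multiple of $n^{-3}$.

**Proposition 4.2 (Escape).** *There is a procedure* Escape *that, given a ladder, runs in time $n^{O(\log n)}$ and generates only cuts in $\mathcal L$. If the ladder is accurate up to $r$, then with probability at least $1/2$ one of these cuts has value outside $[1,r)$.*

We prove this in Section 5. The next lemma supplies the cuts of a ladder.

**Lemma 4.3 (Dense Values).** *Given $S\in\mathcal L$, one can generate a family $\mathcal R\subseteq\mathcal L$ in time $n^{O(k)}$ with the following property. If all cuts in $\mathcal R$ have value at least 1, then for every $y\in[1,f(S)]$ some cut in $\mathcal R$ has value in $[y,(1+\eta)y]$.*

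*Proof.* We form unions and intersections two sets at a time. Whenever we combine two sets, we place both sets, their union and their intersection in $\mathcal R$. Assume that all these cuts have value at least 1. Below, $A$ ranges over sets with $s\in A\subseteq S$ and $|A|\le k$.

**Small sets.** For each $b\notin\operatorname{cl}A$, form $U_b=\bigcup_{a\in A}G_{ab}$, where $G_{ab}\in\mathcal G$ separates $(a,b)$. Each step of this union satisfies
$$f(X\cup G)\le f(X)+f(G)-f(X\cap G)\le f(X)+\Delta.$$
Hence $f(U_b)\le1+k\Delta=1+\eta$.

Now intersect the sets $U_b$ one at a time, ending at $\operatorname{cl}A$. The first value is at most $1+\eta$, and by the same argument each step adds at most $\eta$. For $y\in[1,f(\operatorname{cl}A)]$, the first partial intersection of value at least $y$ thus has value at most $(1+\eta)y$.

**From small sets to $S$.** Keep a table of cuts $W(A)\in\mathcal L$ with $A\subseteq W(A)\subseteq S$, starting from $W(A)=\operatorname{cl}A$. In a *pass*, for every $A$ with $|A|<k$, form $S=\bigcup_{a\in S}W(A+a)$ one set at a time. The intersections generated along the way lie between $A$ and $S$. At the end of the pass, replace $W(A)$ by the best of them if this lowers its value. Perform $n^{k+3}$ passes.

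There are at most $n^k$ entries, with values in $[1,2n^2]$. Hence in some pass no entry drops by more than $\eta/2$. Consider the table at the start of that pass. There is an $A$ with $|A|<k$ such that, writing $v=f(W(A))$,
$$f(W(A+a))\le(1+\eta/2)v\quad\text{for all }a\in S.$$
Otherwise we could start from $\{s\}$ and increase the value $k-1$ times by a factor above $1+\eta/2$, contradicting (1).

All intersections generated for this $A$ have value at least $v-\eta/2\ge(1-\eta/2)v$. By submodularity, each step of the union adds at most $\eta v$. The union starts at value at most $(1+\eta/2)v$ and ends at $f(S)$. Taking the first partial union of value at least $y$ handles $y\in[v,f(S)]$. Since $v\le f(\operatorname{cl}A)$, the first part handles $y\le v$. $\blacksquare$

*Proof of Proposition 3.2.* Let $S$ be a member of $\mathcal G$ of largest value. Repeat the following $k$ times.

1. Compute $\mathcal R$ by Lemma 4.3.
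2. Run Escape $n$ times on every ladder with cuts in $\mathcal R$ and weights in $n^{-3}\mathbb Z\cap[0,n^3]$.
3. Replace $S$ by the cut of largest value generated so far.

Each repetition considers $n^{O(k^2)}$ ladders, which gives the running time.

Consider a repetition in which no cut of value below 1 has appeared by the end of Step 1. We show that one of its ladders is accurate. Starting from $r_0=1$, as long as $(1+\eta)r_{i-1}\le f(S)$, Lemma 4.3 provides $R_i\in\mathcal R$ with
$$(1+\eta)r_{i-1}\le r_i\le(1+\eta)^2r_{i-1}.$$
At the first index $J$ where the condition fails, put $r=(1+\eta)^2r_{J-1}$. Then $(1+\eta)f(S)<r\le n^3$, and $J\le k$ by (1). Since $(1+\eta)^2\le1+\varepsilon$, these cuts with the appropriate weights form a ladder that is accurate up to $r$.

With probability at least $1-2^{-n}$, the repetition therefore either generates a cut of value below 1 or multiplies $f(S)$ by more than $1+\eta$. By (1), the latter cannot happen $k$ times. $\blacksquare$

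## 5 Separation from Comparisons

In this section we prove Proposition 4.2. Fix a ladder that is accurate up to $r$. On other ladders, Escape is simply stopped when it exceeds its time bound.

The main step takes a point $x$ and computes a vector $g$ for which $\langle g,x-\mathbf 1_H\rangle$ is noticeably positive.

### 5.1 Thresholds and Coarse Values

Set $f(\emptyset)=f(V)=0$. This keeps $f$ submodular on the closed sets. Extend it to all $X\subseteq V$ by
$$F(X)=f(\operatorname{cl}X)+n^3|\operatorname{cl}X\setminus X|.$$

Call $X$ *proper* if $\operatorname{cl}X\in\mathcal L$, and in that case call $f(\operatorname{cl}X)$ its *level*. A set is *in range* unless it is proper with level outside $[1,r)$. Whenever the algorithm uses the chain of a vector, it generates the closures of the proper sets in that chain. It has therefore succeeded once it meets a set that is not in range.

The numbers $r_1,\dots,r_{J-1}$ split $\mathbb R$ into $J$ *cells*, $(-\infty,r_1),[r_1,r_2),\dots,[r_{J-1},\infty)$. Let $\lambda_i$ be the uniform distribution on $[r_{i-1},r_i)$, which is contained in cell $i$. Define
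$$\begin{aligned}
\beta(X)&=n^3|\operatorname{cl}X\setminus X|+\mathbf 1[X\text{ is proper}],\\
\chi_\tau(X)&=\mathbf 1[X\text{ is proper, with level}>\tau],\\
\theta_i(X)&=\mathbf 1[X\text{ is proper, with level in a cell above cell }i],\\
c(X)&=\beta(X)+\textstyle\sum_iw_i\theta_i(X).
\end{aligned}$$
The algorithm can evaluate the coarse function $c$ by comparisons with the ladder.

**Lemma 5.1.**

*(a) $F$ is submodular, and $F(\emptyset)=F(V)=F(H)=0$. Moreover, $0\le\beta\le n^4$ and $0\le F,c\le2n^4$, and $c(X)\ge1$ for $X\ne\emptyset,V$.*

*(b) If $X$ is in range, then $F(X)/2\le c(X)\le F(X)$ and*
$$F(X)=\beta(X)+\sum_i(r_i-r_{i-1})\,\mathbb E_{\tau\sim\lambda_i}\chi_\tau(X).$$

*(c) If $X$ is proper with level in cell $i$, then $w_i\le2\varepsilon c(X)$.*

*Proof.* On closed sets, $f(Y)+n^3|Y|$ is nondecreasing and submodular. We have $\operatorname{cl}(X\cup X')=\operatorname{cl}X\cup\operatorname{cl}X'$ and $\operatorname{cl}(X\cap X')\subseteq\operatorname{cl}X\cap\operatorname{cl}X'$. Hence the composition of this function with $\operatorname{cl}$ is submodular, and subtracting $n^3|X|$ gives $F$. The rest of (a) follows from the definitions and $\sum_i w_i\le n^3$.

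If $X$ is not proper, then $F(X)=c(X)=\beta(X)$. If its level is in cell $i$, then
$$\tfrac34r_{i-1}\le r_{i-1}-Jn^{-3}\le1+\textstyle\sum_{j<i}w_j\le r_{i-1}.$$
Together with $r_i\le(1+\varepsilon)r_{i-1}$, this gives (c) and the inequalities in (b). The identity in (b) follows from $v=1+\int_1^r\mathbf 1[v>\tau]\,d\tau$ for $v\in[1,r)$. $\blacksquare$

### 5.2 The Separation Routine

Let $Q=\{h\in[0,1]^V:h_s=1,\ h_t=0\}$, and set
$$\sigma=\ell^{-7}/2,\quad N=n^{14},\quad T=n^{54},\quad D=\lceil5\log n\rceil,\quad\gamma_j=8^{j-D-1}.$$
Note that $\gamma_0\ge n^{-16}$.

A *grid* is a finite family of cuts that includes those of the ladder. Its values split $\mathbb R$ into left-closed, right-open intervals, which we call *gaps*. The algorithm handles gaps by sorting the grid. Each gap $p$ lies in one cell $i(p)$ and carries a *prediction* $h_p\in Q$.

A *weighting* $\rho$ assigns nonnegative numbers to the gaps, summing to 1 within each cell. The *true weighting* $\rho^*_p=\lambda_{i(p)}(p)$ is unknown to the algorithm.

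**Definition 5.2 (Test).** A *test* consists of a vector $d_0\in\mathbb R^V$ and a right-continuous step function $d:\mathbb R\to\mathbb R^V$ whose breakpoints are the values of listed cuts. It is *valid* if
$$\langle d_0,\mathbf 1_H\rangle+\sum_i\mathbb E_{\tau\sim\lambda_i}\langle d(\tau),\mathbf 1_H\rangle\le0.$$
Given a point $x$ and predictions on a grid, its *score* at a weighting $\rho$ is
$$\langle d_0,x\rangle+\sum_p\rho_p\min_{\tau\in p}\langle d(\tau),h_p\rangle.$$

Scores can be computed by sorting the listed cuts together with the grid. The following two procedures call each other. Throughout, $x_s=1$ and $x_t=0$, and $j$ is the recursion depth.

**Procedure Separate$(x,j)$.** If some $x_a>2$, return $\mathbf e_a$. If some $x_a<-1$, return $-\mathbf e_a$. Otherwise, start with the ladder as the grid and with arbitrary predictions, and perform $T$ rounds of the following.

1. Run one copy of Hedge per cell, over the gaps of that cell, for $T$ steps. At each step the copies specify a weighting $\rho$. Obtain a test from FindTest$(x,j,\rho)$, and charge gap $p$ the loss $\min_{\tau\in p}\langle d(\tau),h_p\rangle$.
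2. Average these $T$ tests to obtain the *test of the round*, and add its listed cuts to the grid.
3. Let each new gap inherit the prediction of the gap that contained it. Update this prediction by one step of online gradient descent on $Q$. The loss vector is the value of the round's function $d$ on that gap.

Return the average of the vectors $d_0$ over the rounds, with its $s$-entry set to zero.

**Procedure FindTest$(x,j,\rho)$.** Let $m_i=\sum_{p:\,i(p)=i}\rho_ph_p$.

*Case 1: $|(m_i-x)_a|>n^{-5}$ for some $i,a$.* Let $v=\pm n^5\mathbf e_a$, with the sign of $(m_i-x)_a$. Return $d_0=-v$, with $d=v$ on cell $i$ and $d=0$ elsewhere.

Otherwise, arrange the gaps of each cell, in order, as the leaves of a balanced binary tree. Identify each node $\nu$ with its set of leaves. A *sample* consists of independent variables $z_\nu\sim\mathcal N(0,\sigma^2)$ and $\alpha$, where $\alpha-1$ is exponential with mean 24. It defines
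$$\zeta_p=\sum_{\nu\ni p}z_\nu,\qquad u=\sum_p\rho_p\zeta_ph_p,\qquad\mu=1+\sum_p\rho_p\zeta_p,\qquad y=\alpha x+u.$$
A sample is *tame* if $\max_\nu|z_\nu|\le\sigma\ell$ and $|\mu-1|\le1/2$. Draw $N$ independent samples, and stop Escape if any of them is not tame.

*Case 2: some sample has $\hat c(x+u)>3\hat c(x)$.* For this sample, let $x'=(x+u)/\mu$, so that $x'_s=1$ and $x'_t=0$. Compute $g=\text{Separate}(x',j+1)$, and return
$$d_0=g+(\gamma_{j+1}-\langle g,x'\rangle)\mathbf e_s,\qquad d=\zeta_pd_0\text{ on each gap }p.$$

*Case 3: otherwise.* With bars denoting averages over the samples, return
$$d_0=\overline{\nabla\beta(y)}-\mathbf e_s/n,\qquad d(\tau)=w_i\,\overline{\nabla\chi_\tau(y)}\text{ for }\tau\text{ in cell }i.$$
The listed cuts are the closures of the proper sets in the sampled chains.

**Lemma 5.3 (Size Bounds).** *Starting from depth 0, the recursion has depth at most $D$, and* FindTest *is called only with $j<D$. Every grid has at most $n^{124}$ gaps, and every gap lies in at most $\ell$ tree nodes. Entries of tests are at most $n^8$ in absolute value, and entries of outputs of* Separate *are at most $n^5$.*

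*Proof.* By Lemma 5.1(a), $\hat c(x)\ge x_s-x_t=1$. In Case 2 we have $\hat c(x')>2\hat c(x)$, because $\mu\le3/2$. A point at depth $D$ thus has $\hat c\ge n^5$. Since $\hat c\le6n^4$ on $[-1,2]^V$, such a call returns at once.

A call to Separate adds at most $T^2Nn$ cuts to its grid. This bounds the number of gaps and the depth of the trees.

By induction over the calls, the entries of $d_0$ other than the $s$-entry are at most $n^5$. The same bound follows for the outputs of Separate. In Case 2, $|\zeta_p|\le\sigma\ell^2\le1$, so $\|x'\|_\infty\le2(2+J)\le n$ and all entries are at most $n^7+1$. Cases 1 and 3 are immediate. $\blacksquare$

### 5.3 The Smoothing Lemma

We now bound the expected score in Case 3. Call a sample *bad* if it is not tame, if $\hat c(x+u)>3\hat c(x)$, or if some set in the chain of $y$ is not in range.

**Lemma 5.4 (Smoothing).** *Consider a call to* FindTest *in which Case 1 does not apply. Suppose that the chain of $x$ is in range, and that a sample is bad with probability at most $n^{-12}$. Then for every choice of thresholds $\tau_p\in p$,*
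$$\mathbb E\Big[\langle\nabla\beta(y),x\rangle+\sum_p\rho_pw_{i(p)}\langle\nabla\chi_{\tau_p}(y),h_p\rangle\Big]\ge\frac{13}{96}-O(1/n).$$

*Proof.* **Decomposing the thresholds.** For a node $\nu$, let $\psi_\nu(X)=1$ if $X$ is proper and one of the following holds:

- $\nu$ is a left child, and the level of $X$ lies in a gap of its sibling;
- $\nu$ is a leaf $p$, and the level of $X$ lies in $p$ and exceeds $\tau_p$.

Otherwise let $\psi_\nu(X)=0$. A level exceeds $\tau_p$ exactly when it lies in a higher cell, in a higher gap of the same cell, or above $\tau_p$ within $p$. Hence
$$\chi_{\tau_p}=\theta_{i(p)}+\sum_{\nu\ni p}\psi_\nu.$$

Let $w_\nu$ be the weight of the cell containing $\nu$. For any $X$, at most $\ell$ of the values $\psi_\nu(X)$ are nonzero, and the corresponding nodes lie in the cell of its level. Lemma 5.1(c) gives
$$\sum_\nu w_\nu\psi_\nu\le2\varepsilon\ell\,c.\tag{3}$$

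Put $v_\nu=\sum_{p\in\nu}\rho_ph_p$, so that $y=\alpha x+\sum_\nu z_\nu v_\nu$. The expression inside the expectation equals
$$\langle\nabla c(y),x\rangle+\sum_\nu w_\nu\langle\nabla\psi_\nu(y),v_\nu\rangle+\sum_iw_i\langle\nabla\theta_i(y),m_i-x\rangle.\tag{4}$$
Since Case 1 does not apply, the last sum is at most $n^3\cdot n\cdot n^{-5}=1/n$ in absolute value.

**Integrating by parts.** For a Lipschitz function $\phi$ of one variable,
$$\mathbb E\phi'(\alpha)=\frac{\mathbb E\phi(\alpha)-\phi(1)}{24}\qquad\text{and}\qquad\mathbb E\phi'(z_\nu)=\frac{\mathbb E[z_\nu\phi(z_\nu)]}{\sigma^2}.$$
Let $z_{\max}=\max_\nu|z_\nu|$. By Observation 2.2 and (3),
$$\mathbb E\langle\nabla c(y),x\rangle=\frac{\mathbb E\hat c(y)-\mathbb E\hat c(x+u)}{24},\tag{5}$$
$$\sum_\nu w_\nu\mathbb E\langle\nabla\psi_\nu(y),v_\nu\rangle=\frac1{\sigma^2}\,\mathbb E\sum_\nu w_\nu z_\nu\hat\psi_\nu(y)\ge-\mathbb E\Big[\frac{2\varepsilon\ell z_{\max}}{\sigma^2}\,\hat c(y)\Big].\tag{6}$$

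**Discarding bad samples.** Consider $\hat c(x+u)$, $\hat F(y)$ and the bracketed variable in (6). Each is nonnegative and at most $n^4\ell^{O(1)}(\alpha+z_{\max}/\sigma)^2$. There are polynomially many nodes, so $z_{\max}/\sigma$ has fourth moment $O(\log^2n)$. Each of the three variables therefore has $L^2$-norm at most $n^5$. By Cauchy–Schwarz, bad samples contribute at most $1/n$ to its expectation.

On a tame sample, $2\varepsilon\ell z_{\max}/\sigma^2\le4/\ell\le1/48$. Hence (6) is at least $-\mathbb E\hat c(y)/48-1/n$. Similarly, $\mathbb E\hat c(x+u)\le3\hat c(x)+1/n$.

Finally, $\hat F$ is convex and $\mathbb Ey=25x$. Lemma 5.1(b) and Jensen's inequality give
$$\mathbb E\hat c(y)\ge\tfrac12\mathbb E\hat F(y)-\tfrac1n\ge\tfrac{25}2\hat F(x)-\tfrac1n\ge\tfrac{25}2\hat c(x)-\tfrac1n.$$
Combining these bounds with (4) and (5), the expectation is at least
$$\Big(\frac1{48}\cdot\frac{25}2-\frac3{24}\Big)\hat c(x)-O(1/n)=\frac{13}{96}\hat c(x)-O(1/n).$$
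The lemma follows since $\hat c(x)\ge1$. $\blacksquare$

### 5.4 Proof of Proposition 4.2

Escape starts from any $x\in Q$ and repeats the following $n^{44}$ times. It computes $g=\text{Separate}(x,0)$, and replaces $x$ by the Euclidean projection of $x-\gamma_0n^{-11}g$ onto $Q$.

Each call to Separate makes at most $T^2$ calls to FindTest, and each of these makes at most one recursive call. By Lemma 5.3, there are at most $n^{600\log n}$ calls and samples in total. Apart from recursion, each call takes polynomial time. The running time is therefore $n^{O(\log n)}$.

Let $\mathcal E$ be the event that the following hold in every call to FindTest that draws samples.

- **(E1)** Every sample is tame and satisfies $|\sum_p\rho_p^*\zeta_p|\le1/2$.
- **(E2)** If a sample is bad with probability greater than $n^{-12}$, then some drawn sample is bad.
- **(E3)** In every coordinate, $\overline{\nabla\beta(y)}$ is within $n^{-2}$ of its expectation, and $\overline{\nabla\chi_\tau(y)}$ is within $n^{-6}$ of its expectation for every $\tau$.

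**Lemma 5.5.** *The event $\mathcal E$ has probability at least $1/2$.*

*Proof.* Condition on the history before a call. For any weighting $\rho'$, the sum $\sum_p\rho'_p\zeta_p$ is a centered Gaussian with variance
$$\sigma^2\sum_\nu\rho'(\nu)^2\le\sigma^2\sum_\nu\rho'(\nu)\le\sigma^2\ell J\le(2\ell)^{-2}.$$
This applies to both $\rho$ and $\rho^*$. A sample therefore violates (E1) with probability at most $n^{O(1)}e^{-\ell^2/2}$.

Condition (E2) fails with probability at most $(1-n^{-12})^N\le e^{-n^2}$. There are at most $2^n$ distinct functions $\chi_\tau$, so by Hoeffding's inequality (E3) fails with probability $e^{-\Omega(n^2)}$. Since $\ell^2/2\ge20000\log^2n$, a union bound over all calls and samples completes the proof. $\blacksquare$

**Lemma 5.6 (Separation).** *Suppose that $\mathcal E$ holds and that every chain used by the algorithm is in range. Then every output $g$ of* Separate$(x,j)$ *satisfies $\langle g,x-\mathbf 1_H\rangle\ge\gamma_j$.*

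*Proof.* We use downward induction on $j$. A call that returns at once has $\langle g,x-\mathbf 1_H\rangle\ge1$, and this covers $j=D$. Consider any other call. We first show that each test returned by FindTest$(x,j,\rho)$ is valid and has score at least $4\gamma_j$ at $\rho$. Note that $4\gamma_j\le1/16$.

**Case 1.** The two terms in the validity condition cancel. The score is $\langle v,m_i-x\rangle>1$.

**Case 2.** By induction, $\langle d_0,\mathbf 1_H\rangle=\gamma_{j+1}-\langle g,x'-\mathbf 1_H\rangle\le0$. The left side of the validity condition equals
$$\Big(1+\sum_p\rho^*_p\zeta_p\Big)\langle d_0,\mathbf 1_H\rangle,$$
which is nonpositive by (E1). The score is $\langle d_0,x+u\rangle=\mu\gamma_{j+1}\ge4\gamma_j$.

**Case 3.** By (2) and Lemma 5.1, every sample satisfies
$$\langle\nabla\beta(y),\mathbf 1_H\rangle+\sum_i(r_i-r_{i-1})\,\mathbb E_{\tau\sim\lambda_i}\langle\nabla\chi_\tau(y),\mathbf 1_H\rangle\le F(H)=0.$$
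Replacing $r_i-r_{i-1}$ by $w_i$ changes the left side by at most $Jn^{-2}\le1/n$. The term $-\mathbf e_s/n$ in $d_0$ absorbs this change, so the test is valid.

No drawn sample is bad, so by (E2) the hypotheses of Lemma 5.4 hold. Both that lemma and (E3) hold for all choices of thresholds, including those that attain the minima in the score. The sampling error is at most $2n\cdot n^{-2}+n^3\cdot n\cdot n^{-6}$. Hence the score is at least $13/96-O(1/n)\ge1/16$.

**Combining the tests.** The losses given to Hedge are at most $n^9$ in absolute value. The average regret, summed over cells, is thus at most $2Jn^9\sqrt{\ell/T}\le\gamma_0$. A minimum of averages is at least the average of the minima, so the test of each round has score at least $3\gamma_j$ at *every* weighting. It is also valid, being an average of valid tests.

Apply this to $\rho^*$, and write $h(\tau)$ for the prediction of the gap containing $\tau$ during the round. Subtracting the validity condition gives
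$$\langle d_0,x-\mathbf 1_H\rangle+\sum_i\mathbb E_{\tau\sim\lambda_i}\langle d(\tau),h(\tau)-\mathbf 1_H\rangle\ge3\gamma_j.\tag{7}$$

For each fixed $\tau$, the vectors $h(\tau)$ are the iterates of online gradient descent with loss vectors $d(\tau)$, however the gaps are subdivided. Since $\mathbf 1_H\in Q$, the average over rounds of the sum in (7) is at most $Jn^9\sqrt{n/T}\le\gamma_0$. The average of $\langle d_0,x-\mathbf 1_H\rangle$ is therefore at least $2\gamma_j$. Setting the $s$-entry to zero has no effect, because $(x-\mathbf 1_H)_s=0$. $\blacksquare$

We are now ready to prove Proposition 4.2.

*Proof of Proposition 4.2.* Suppose that $\mathcal E$ holds and that every generated cut has value in $[1,r)$. By Lemmas 5.3 and 5.6, each iteration of Escape has $\|g\|_2^2\le n^{11}$ and $\langle g,x-\mathbf 1_H\rangle\ge\gamma_0$. It therefore lowers $\|x-\mathbf 1_H\|_2^2$ by at least $\gamma_0^2n^{-11}\ge n^{-43}$.

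This quantity starts below $n$, so it cannot fall by that much $n^{44}$ times. Hence, whenever $\mathcal E$ holds, some generated cut has value outside $[1,r)$. Lemma 5.5 completes the proof. $\blacksquare$
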